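\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theo*}{Theorem}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}

\numberwithin{equation}{section}

\begin{document}

\title[Torsion groups of automorphisms]{Torsion groups of automorphisms of affine PI-algebras and of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that torsion subgroups of $\Aut(A)$ are locally finite for every finitely generated PI-algebra $A$ over a commutative ring, and that the same holds for automorphism groups of finitely generated field extensions. This solves the Burnside problem for Cremona groups and polynomial Cremona groups of any rank over any field. We also remove the representability assumption from the analog of Selberg's theorem for PI-algebras.
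\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finitely generated associative algebra over a commutative ring $\Phi$, and let $\Aut(A)$ be the group of its $\Phi$-linear automorphisms. For a field $\F$, the groups $\Aut(\F[x_1,\ldots,x_n])$ and $\Aut(\F(x_1,\ldots,x_n))$ are known as the \emph{polynomial Cremona group} and the \emph{Cremona group} of rank $n$.

Two classical theorems control torsion in a finitely generated linear group. If the group is torsion, then it is finite (W.~Burnside and I.~Schur). In characteristic zero it is \emph{virtually torsion free}, that is, some subgroup of finite index has no torsion (A.~Selberg).

Building on work of H.~Bass and A.~Lubotzky \cite{BL}, O.~Bezushchak, A.~Petravchuk and E.~Zelmanov \cite{BPZ} obtained analogs of both theorems for $\Aut(A)$, where $A$ is a commutative algebra or, more generally, a PI-algebra. They assume that $A$ has no additive torsion. For Selberg's theorem they also assume that $A$ is \emph{representable}, i.e. embeds in a matrix algebra over a commutative ring. The first assumption excludes, for instance, all polynomial Cremona groups in prime characteristic. For these, local finiteness is obtained in \cite{BPZ} only for subgroups of bounded exponent.

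We show that the Burnside--Schur theorem holds with no additional assumptions.

\begin{theorem}\label{T1}
Let $A$ be a finitely generated PI-algebra over a commutative ring. Then every torsion subgroup of $\Aut(A)$ is locally finite.
\end{theorem}

The main part of the proof concerns birational automorphisms.

\begin{theorem}\label{T2}
Let $K$ be a finitely generated extension of an arbitrary field $\F$. Then every torsion subgroup of $\Aut_\F(K)$ is locally finite.
\end{theorem}

\begin{corollary}
For every field $\F$ and every $n$, finitely generated torsion subgroups of $\Aut(\F(x_1,\ldots,x_n))$ and of $\Aut(\F[x_1,\ldots,x_n])$ are finite.
\end{corollary}

For complex surfaces theorem \ref{T2} is due to S.~Cantat \cite{Cantat}. For surfaces in any characteristic it follows from the work of A.~Lonjou, P.~Przytycki and C.~Urech \cite{LPU}. In higher dimensions and characteristic zero, results of Yu.~Prokhorov and C.~Shramov \cite{PS} and C.~Birkar \cite{Birkar} imply that a finitely generated torsion subgroup has bounded exponent. To our knowledge, its finiteness was open already for the complex Cremona group of rank $3$.

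In Selberg's theorem additive torsion has to be excluded, but representability turns out to be unnecessary.

\begin{theorem}\label{T3}
Let $A$ be a finitely generated PI-algebra over a commutative ring, with torsion free additive group. Then
\begin{enumerate}
\item[(a)] every finitely generated subgroup of $\Aut(A)$ is virtually torsion free;
\item[(b)] the whole group $\Aut(A)$ is virtually torsion free if $A$ is finitely generated as a ring.
\end{enumerate}
\end{theorem}

It was observed in \cite{BPZ} that theorem \ref{T3} would follow from a conjecture on algebras whose radical has zero square. An example at the end of the paper shows that this conjecture fails, so our argument is different.

The proof of theorem \ref{T2} starts with a result on degrees of birational maps (see \textbf{\ref{nef}} for the definition).

\begin{theorem}\label{T4}
Let $G$ be a group of birational automorphisms of a variety over an algebraically closed field, generated by a finite symmetric set $S\ni1$. Suppose that $\lim_m(\deg g^m)^{1/m}=1$ for every $g\in G$. Then $\max_{g\in S^r}\deg g$ is bounded by a polynomial in $r$.
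\end{theorem}

For degrees of iterates of a single map see \cite{Dang,Hu,Xie}; no novelty is claimed for cyclic groups. The first half of the proof is an analog of the Berger--Wang theorem \cite{BW}. It adapts J.~Xie's recursive inequalities \cite{Xie} to products of different maps, in the manner of the avalanche principle \cite{GS}.

Theorem \ref{T2} is then proved over finite fields. By the theorem of E.~Breuillard, B.~Green and T.~Tao \cite{BGT}, an infinite torsion group has superpolynomially many elements of polynomially bounded degree. One of them is therefore tangent to the identity to a high order at a sufficiently general point. A Wronskian turns this tangency into a gap between two measures of local positivity of an almost invariant divisor. The gap gives an invariant subfield, and we use induction. The principle that such a gap yields a fibration comes from \cite{EKL,HK}, where the characteristic is zero. Our use of the Cartier operator follows \cite{MS}.

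\section{Preliminaries}

Throughout, $S$ is a finite symmetric generating set of a group $G$, and $1\in S$. The letter $c$ denotes positive constants that may change from line to line.

\subsection{}\label{red} Subgroups of finite index in finitely generated groups are finitely generated. A finitely generated torsion group is finite if it is solvable or linear over a field.

We may assume that our algebras contain $1$: replace $\Phi$ by its image in $\End(A)$ and adjoin it. If $G\le\Aut(A)$ is finitely generated, then $G$ acts faithfully on a finitely generated subring of $A$. This subring is generated by generators $a_j$ of $A$ and by the coefficients in expressions for $s(a_j)$, $s\in S$; see \cite[2.1]{BPZ}. Hence it suffices to prove theorems \ref{T1} and \ref{T3} for finitely generated rings. In the same way, theorem \ref{T2} reduces to fields that are finitely generated over the prime field.

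\subsection{}\label{PI} Let $A$ be a finitely generated PI-algebra over $\mathbb Z$ or over a field. Its Jacobson radical is nilpotent \cite{Braun} and is the intersection of the finitely many minimal prime ideals. For a prime ideal $P$, the ring of central fractions of $A/P$ is finite-dimensional over its center, which is a finitely generated field over the base. Over an algebraically closed field the simple $A$-modules have bounded finite dimensions. See \cite{Rowen} for these facts and for the theorems of A.~I.~Shirshov and A.~Regev used in section \ref{secPI}.

\subsection{}\label{nef} Let $K$ be a finitely generated field of transcendence degree $N\ge1$ over an algebraically closed field. A \emph{nef class} is a nef real Cartier class on a normal projective model of $K$, identified with its pullbacks to higher models. Intersection products of nef classes are nonnegative and invariant under automorphisms of $K$. The following inequalities hold in any characteristic; see \cite{Dang,Laz}.

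\emph{Siu's inequality.} If $A,B$ are nef, $A^N>0$ and $\lambda>N(BA^{N-1})/A^N$, then $\lambda A-B$ is big. Restricting to general complete intersections and using continuity, we get
\begin{equation}\label{siu}
(\Theta A^m)(\Theta BC)\le m\,(\Theta BA^{m-1})(\Theta AC),
\end{equation}
where $\Theta$ and $C$ are products of $N-m$ and $m-1$ nef classes respectively.

\emph{Dang's inequality.} If $C$ is a product of $N-j$ nef classes, then
\begin{equation}\label{dang}
(A^N)(B^jC)\le (N-j+1)^j\,(B^jA^{N-j})(A^jC).
\end{equation}

Fix a nef class $H$ with $H^N>0$ and put
$$d_j(g)=\big((gH)^jH^{N-j}\big)/H^N,\qquad \mu_j=d_j/d_{j-1},\qquad \deg g=d_1(g).$$
Then $d_0=d_N=1$, and $d_j(gh)\le c\,d_j(g)d_j(h)$ by (\ref{dang}). The Khovanskii--Teissier inequalities say that $\mu_1\ge\cdots\ge\mu_N$. Another choice of $H$ changes the degrees by bounded factors.

\subsection{}\label{weil} By Weil's regularization theorem, a group $G$ of birational maps of bounded degree acts by automorphisms on some projective model; see \cite{Yang} for a proof in any characteristic. \emph{If such a group is finitely generated and torsion, then it is finite.} Indeed, its image in the linear group of the N\'eron--Severi space is finite. The kernel preserves an ample class and so lies in an algebraic group. Chevalley's structure theorem and \textbf{\ref{red}} now apply.

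\subsection{} We need the following form of \cite[Remark 1.5 and Theorem 1.6]{BGT}.

\begin{theo*}[\cite{BGT}]
Let $X\ni1$ be a finite symmetric subset of a group, with $|X^3|\le\kappa|X|$. There are subgroups $P\vartriangleleft G_0$ such that $P\subseteq X^8$, the group $G_0/P$ is nilpotent of class at most $c(\kappa)$, and $X$ is covered by $c(\kappa)$ left cosets of $G_0$.
\end{theo*}

\begin{lemma}\label{growth}
Let $G$ be a finitely generated torsion group and let $d\ge1$. For all sufficiently large $r$, every quotient $\bar G$ of $G$ with $\bar S^r\ne\bar S^{r-1}$ satisfies $|\bar S^r|>r^d$.
\end{lemma}

\begin{proof}
Suppose that $|\bar S^r|\le r^d$. Then $|\bar S^{3m}|\le 3^{3d}|\bar S^m|$ for some $m$ between $\sqrt r$ and $r/10$. Apply the theorem to $X=\bar S^m$. The number of cosets in $\bar S^jG_0$ increases strictly with $j$ until all cosets are exhausted. Since $m$ is large, the index of $G_0$ is bounded in terms of $d$. The group $G$ has finitely many subgroups of a given index, and for each of them the largest nilpotent quotient of a given class is finite. Hence $|\bar G:P|\le c$, where $c$ depends only on $G$ and $d$. So $\bar G=\bar S^{c}P=\bar S^{r-1}$ for large $r$.
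\end{proof}

\section{Growth of degrees}

In this section $G$ satisfies the assumptions of theorem \ref{T4}. We write $B\le A$ if $BC\le AC$ for all products $C$ of $N-1$ nef classes.

\begin{lemma}\label{aval}
Let $0<\iota<N$ and $\eta(g,h)=d_\iota(gh)/(d_\iota(g)d_\iota(h))$. Then
$$c^{-1}\eta(g,h)\,H\le\mu_\iota(h)^{-1}\,hH+\mu_{\iota+1}(g)\,g^{-1}H,$$
where $c$ depends only on $N$.
\end{lemma}

\begin{proof}
Put $\rho=\mu_\iota(h)\mu_{\iota+1}(g)$ and $A=hH+\rho\,g^{-1}H$. Then $A^N\ge\rho^{N-\iota}d_\iota(gh)H^N$. By (\ref{dang}),
$$HA^{N-1}\le cH^N\sum_{j=0}^{N-1}\rho^{N-1-j}d_j(h)d_{j+1}(g).$$
The ratio of the $j$-th summand to the preceding one is $\mu_j(h)\mu_{j+1}(g)/\rho$. It is at least $1$ for $j\le\iota$ and at most $1$ for $j\ge\iota$. So the largest summand is $\rho^{N-\iota}d_{\iota-1}(h)d_\iota(g)$. Siu's inequality gives $\eta(g,h)\mu_\iota(h)H\le cA$.
\end{proof}

\begin{lemma}\label{subexp}
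We have $\log\max_{g\in S^r}\deg g=o(r)$.
\end{lemma}

\begin{proof}
The limits $\chi_j=\lim_r r^{-1}\log\max_{S^r}d_j$ exist, and $\chi_0=\chi_N=0$. Suppose that $\chi_1>0$. Let $\iota$ be the least index at which $\chi_j$ is maximal, and put $\gamma=\chi_\iota-\chi_{\iota-1}>0$. For a word $w$ in the alphabet $S$ let
$$\df(w)=\chi_\iota|w|-\log(c\,d_\iota(w)),$$
where $c$ is the constant of submultiplicativity. Then $\df(ww')\ge\df(w)+\df(w')$. By Fekete's lemma there are words of every length with $\df\le0$. Fix a small $\varepsilon>0$, and then a large $m$ such that $\df(w)\ge-\varepsilon(|w|+m)$ for all $w$.

Take a word $W$ of very large length $M$ with $\df(W)\le0$. Call an interval $I$ of $W$ \emph{bad} if $|I|\ge m$ and $\df(I)>20\varepsilon|I|$. If disjoint bad intervals have total length $T$, then they leave at most $M/m+1$ gaps, and so $0\ge20\varepsilon T-3\varepsilon M$. The union of all bad intervals is covered by two families of disjoint bad intervals. It therefore contains at most $3M/10$ letters, and at least $2M/5-1$ cuts between letters are adjacent to no letter of this union. Among these cuts we can find two, at distance at least $3m$, that have the same $m$ letters on the left and the same $m$ letters on the right. Let $w$ be the word between them.

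Let $a$ be maximal with $3\cdot2^am\le|w|$. Cut $w$ into blocks at the distances $m,2m,4m,\ldots,2^am$ from each of its ends. Adjacent blocks have lengths within a factor $8$ of each other. If $I$ is a block or a union of two adjacent blocks, then $I$ ends a prefix of $w$, or begins a suffix of $w$, of length at most $2|I|$. This prefix or suffix is not bad. Hence
$$-2\varepsilon|I|\le\df(I)\le42\varepsilon|I|.$$
The same bounds hold for the last block followed by the first one, because this word occurs in $W$ around a chosen cut.

Let $g_1,g_2,\ldots$ be the consecutive blocks of $www\cdots$, and let $l_j\ge m$ be their lengths. The bounds above and the definition of $\chi_{\iota\pm1}$ give
\begin{gather*}
\log\mu_\iota(g_j)\ge(\gamma-O(\varepsilon))l_j,\qquad \log\mu_{\iota+1}(g_j)\le O(\varepsilon)l_j,\\
\log\eta(g_j,g_{j+1})\ge-O(\varepsilon)\min(l_j,l_{j+1}),
\end{gather*}
with absolute implied constants. Put $a_j=\deg(g_1\cdots g_j)$ and $a_0=1$. Apply $g_1\cdots g_j$ to the inequality of lemma \ref{aval} and intersect with $H^{N-1}$:
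$$c^{-1}\eta(g_j,g_{j+1})\,a_j\le\mu_\iota(g_{j+1})^{-1}a_{j+1}+\mu_{\iota+1}(g_j)\,a_{j-1}.$$
We claim that $a_j\ge e^{\gamma l_j/2}a_{j-1}$. For $j=1$ this follows from $\mu_1\ge\mu_\iota$. If it holds for $j$, then the last summand above is at most half of the left-hand side, and the claim for $j+1$ follows. Thus the degrees of the powers of $w$ grow exponentially, a contradiction.
\end{proof}

To pass to polynomial growth we use induction in an abstract setting. Let $G$ act linearly on a convex cone. A \emph{Siu form} of degree $n$ on this cone is a symmetric nonnegative multilinear product $A_1\cdots A_n$ that satisfies (\ref{siu}) with $n$ in place of $N$, and for which
$$gA_1\cdots gA_n\le c\,A_1\cdots A_n$$
with one constant $c$ for all $g\in G$ and all $A_i$. The relation $\le$ is defined as before. Note that $B\le A$ implies $gB\le c^2gA$. Given $H$ with $H^n>0$, put
$$\delta(r)=\max\{\,g_1H\cdots g_nH \mid g_i\in S^r\,\},$$
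and let $L_r=g_1H+\cdots+g_nH$ for a tuple that attains the maximum. Thus $L_r^n\ge\delta(r)$.

\begin{lemma}\label{poly}
For any Siu form, if $\log\delta(r)=o(r)$, then $\delta(r)$ is bounded by a polynomial.
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. Let $n\ge1$. For each $i$ there is an $r$ with $\delta(r+i)\le2\delta(r)$. For $g\in S^i$ we then have $gL_r\cdot L_r^{n-1}\le2n^nL_r^n$, and so $gL_r\le2n^{n+1}L_r$. By (\ref{siu}), $L_rH^{n-1}>0$. Let $\theta_i$ be the multiple of $L_r$ with $\theta_iH^{n-1}=1$. Then $\theta_i\le cH$.

Enlarge the cone to the cone of sequences $(A_i)$ such that $A_i\le aH$ for some $a$ independent of $i$. The limit of the products along a nonprincipal ultrafilter is again a Siu form. The element $\theta=(\theta_i)$ satisfies
$$\theta H^{n-1}=1,\qquad g\theta\le c\,\theta\quad\text{for all } g\in G.$$
Let $\nu\ge1$ be maximal with $\theta^\nu H^{n-\nu}>0$. All products that contain $\theta^{\nu+1}$ vanish. For $0\le j\le\nu$ put
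$$\delta_j(r)=\max\{\,\theta^j\,g_1H\cdots g_{n-j}H \mid g_i\in S^r\,\}.$$
Multiplication by $\theta^\nu$ gives a Siu form of degree $n-\nu$, and $\delta_\nu\le c\delta$. By induction $\delta_\nu$ is polynomially bounded.

Let $t_r$ be the least $t\ge1$ such that $t^j\delta_j(r)\le t^\nu\delta_\nu(r)$ for all $j\le\nu$. Fix $r$ and put
$$t=t_{2r},\qquad u=\delta_\nu(2r)/\delta_\nu(r),\qquad M=t\theta+g_1H+\cdots+g_{n-\nu}H,$$
where the elements $g_i\in S^r$ attain $\delta_\nu(r)$. Then $M^n\ge t^\nu\delta_\nu(r)$. For $g\in S^{2r}$, both $M^n$ and $gH\cdot M^{n-1}$ are at most $ct^\nu\delta_\nu(2r)$. Hence $gH\le cuM$ for $g\in S^{2r}$. It follows that $gM\le cuM$ for $g\in S^r$, and therefore $gH\le cu^3M$ for $g\in S^{4r}$. Since $t\theta\le M$, we obtain
$$t^j\delta_j(4r)\le cu^{3n}M^n\le cu^{3n}t^\nu\delta_\nu(4r).$$
Thus $t_{4r}\le c\,(\delta_\nu(2r)/\delta_\nu(r))^{3n}\,t_{2r}$. Multiplying these inequalities over $r=1,2,4,\ldots$, we get $t_{2^j}\le c^j\delta_\nu(2^j)^{3n}$. As $\delta(r)\le t_r^\nu\delta_\nu(r)$ and $\delta$ is nondecreasing, the lemma follows.
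\end{proof}

\begin{proof}[Proof of theorem \ref{T4}]
By Siu's inequality $gH\le N(\deg g)H$. So lemma \ref{subexp} gives $\log\delta(r)=o(r)$ for the intersection product, and lemma \ref{poly} applies.
\end{proof}

\section{Linear systems in prime characteristic}\label{secLS}

In this section $\F$ is the algebraic closure of $\mathbb Z/p\mathbb Z$, and $K$ is finitely generated over $\F$ of transcendence degree $N$. We fix a subfield $k\supseteq\F$ such that $K/k$ is a regular extension of transcendence degree $n\ge1$.

Choose smooth affine varieties $U\to Y$ with function fields $K$ and $k$, and functions $z=(x,y)=(x_1,\ldots,x_n,y_1,\ldots,y_{N-n})$, with the following properties. The nonempty fibers of $U\to Y$ are irreducible, the $y_j$ are \'etale coordinates on $Y$, and $z$ is a finite \'etale map from $U$ onto the complement of a hypersurface in $\mathbb A^N$. Let $\UU_0\subseteq\UU$ be finite generating sets of $\OO(Y)$ and $\OO(U)$ that contain $y$ and $z$ respectively.

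We regard divisors as functions on the set of all divisorial valuations $v$ of $K/\F$. The polar divisor $(f)_\infty$ has values $\max(0,-v(f))$ and defines a nef class. Let $\omega(v)$ be the order of $dz=dz_1\wedge\cdots\wedge dz_N$ along $v$. A \emph{divisor} will mean an integral combination of $\omega$ and polar divisors. Put
$$\Gamma(D)=\{f\in K\mid v(f)+D(v)\ge0\text{ for all }v\},$$
$$H=\sum_{u\in\UU}(u)_\infty,\qquad H_0=\sum_{u\in\UU_0}(u)_\infty,\qquad D^+=D+\omega+3H.$$
The spaces $\Gamma(D)$ are finite-dimensional. From now on $\le$ denotes pointwise inequality; for instance, $\omega\ge-2H$. We write $D\preceq D'$ if $\Gamma(m(D'-D))\ne0$ for some $m\ge1$. For an automorphism $g$ we have $g\Gamma(D)=\Gamma(gD)$, and $g\omega-\omega$ is principal.

Let $\deg_iD$ be the degree of $D$ as a divisor of the function field of one variable $K/\F(z_j:j\ne i)$, and let $\|D\|=\sum_i\deg_iD$. Then $\deg_1H_0=0$ and $\|gH\|\le N\,gH\cdot H^{N-1}$.

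Let $\partial^\alpha$ be the Hasse derivatives, that is, the Taylor coefficients with respect to $z$. The derivatives $\partial_x^\alpha$ are $k$-linear. For a finite-dimensional $\F$-subspace $V\subset K$ consider the matrices
$$J_l(V)=(\partial^\alpha f)_{|\alpha|\le l},\qquad J_l^x(V)=(\partial_x^\alpha f)_{|\alpha|\le l},$$
where $f$ runs over a basis of $V$. We say that $V$ \emph{separates $l$-jets} if the rows of $J_l(V)$ are independent over $K$. Separation at a point is defined by evaluating the matrix. If $V$ and $V'$ separate $l$-jets and $l'$-jets, then the span $VV'$ separates $(l+l')$-jets. Put
$$\sigma(D)=\sup\{\,l/m\mid\Gamma(mD)\text{ separates $l$-jets}\,\}.$$
This function is homogeneous, superadditive and monotone for $\preceq$, and $\sigma(H)\ge1$. If $\Gamma(mD)$ separates $l$-jets, then its span over $\F(z_2,\ldots,z_N)$ has dimension greater than $l$. Therefore
\begin{equation}\label{sigma}
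\sigma(D)\le\deg_1D.
\end{equation}

\begin{lemma}\label{wr}
Let $R=\binom{l+N}{N}$ and $f_1,\ldots,f_R\in\Gamma(D)$. Then the Wronskian $\det(\partial^\alpha f_j)_{|\alpha|\le l}$ lies in $\Gamma\big(RD+\frac{Rl}{N+1}\,\omega\big)$.
\end{lemma}

\begin{proof}
Each $v$ is a prime divisor on a smooth open subset of some model. There the bundle of $l$-jets of $\OO(D)$ is filtered with quotients $\OO(D)\otimes\mathrm{Sym}^j\Omega^1$, $j\le l$. Its determinant is the divisor in the statement.
\end{proof}

Given a point $\xi\in U(\F)$ and a monomial order, the \emph{initial exponent} of a nonzero $f\in\OO_\xi$ is the least exponent in its expansion in $z-z(\xi)$. It is additive on products.

\begin{lemma}\label{frob}
Let $D$ be a divisor with $D\ge-aH$ for some $a$.
\begin{enumerate}
\item[(a)] If $q$ is a power of $p$, $f\in\Gamma(qD)$ and $|\alpha|<q$, then $\partial^\alpha f\in\Gamma(qD^+)$.
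\item[(b)] If $\Gamma(mD)\cap\OO_\xi$ has an element with initial exponent $\gamma$, then $\Gamma(D^+)\cap\OO_\xi$ has an element with an initial exponent $\gamma'$ such that $\gamma'_i\ge\gamma_i/m-2$ for all $i$.
\item[(c)] The space $\Gamma(D^+)$ separates $l$-jets whenever $0\le l<\sigma(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $z(\xi)=0$. Write $f\in\Gamma(qD)$ as $f=\sum f_\beta^qz^\beta$ with $0\le\beta_i<q$. The iterated Cartier operator sends $z^{(q-1,\ldots,q-1)-\beta}f\,dz$ to $f_\beta\,dz$. The first form has order at least $-q(D+2H)(v)$ along $v$. The operator is $q^{-1}$-linear and preserves regularity along $v$. Hence $f_\beta\in\Gamma(D+\omega+2H)$. Since $\partial^\alpha f=\sum f_\beta^q\,\partial^\alpha z^\beta$ for $|\alpha|<q$, this proves (a).

If $f\in\OO_\xi$, then all $f_\beta$ lie in $\OO_\xi$. Different summands $f_\beta^qz^\beta$ have no monomials in common. So if $f$ has initial exponent $\gamma$, then some $f_\beta$ has initial exponent $\lfloor\gamma/q\rfloor$. Now let $q$ be large and $j=\lfloor q/m\rfloor$. Then $\Gamma(mD)^j\subseteq\Gamma(q(D+H))$. Applying the above to $D+H$ and to the $j$-th power of the given element, we get (b).

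For (c), choose $m$ and $\xi$ such that $\Gamma(mD)$ separates $(ml+1)$-jets at $\xi$, and use an order that refines the total degree. For large $q$, every $q\alpha$ with $|\alpha|\le l$ is an initial exponent in $\Gamma(mD)^j$. So every such $\alpha$ is an initial exponent in $\Gamma(D^+)$.
\end{proof}

\begin{lemma}\label{two}
Suppose that $V$ is regular and separates $t$-jets at each of two distinct points $\eta,\eta'\in U(\F)$. Let $W=V\Gamma(H)$. Then for some $m\ge1$ the space $W^{2m}$ maps onto $\OO_\eta/\mm_\eta^{mt+1}\oplus\OO_{\eta'}/\mm_{\eta'}^{mt+1}$.
\end{lemma}

\begin{proof}
The system $W$ embeds a neighborhood of $\eta,\eta'$ in a projective space. Let $X$ be the closure of the image. Since $W$ separates $(t+1)$-jets at $\eta$, the Seshadri constant of $\OO_X(1)$ at $\eta$ is at least $t+1$. So $\OO(1)-(t+\frac12)E$ is ample on the blowup of $\eta$, where $E$ is the exceptional divisor; see \cite[5.1]{Laz}. For large even $m$ we have $W^m=H^0(X,\OO(m))$, and this space contains an element that has order greater than $mt$ at $\eta$ and does not vanish at $\eta'$. Its products with $W^m$ give the second summand. The first one is obtained symmetrically.
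\end{proof}

\begin{lemma}\label{height}
Let $E\ge0$, $h=\|E\|$ and $0\ne f\in\Gamma(E)$. Let $Z$ be a nonempty closed fiber of $U\to Y$.
\begin{enumerate}
\item[(a)] The function $f$ is a unit on $U$ outside the zeros of a nonzero polynomial in $z$ of degree at most $2h$. Its order is at most $h$ at every closed point where it is regular.
\item[(b)] If $f$ is a unit at the generic point of $Z$, then the same holds for $f|_Z$, with a polynomial in $x$.
\item[(c)] Functions that are regular at the generic point of $Z$ and linearly dependent over $k$ become linearly dependent over $\F$ on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The irreducible polynomial $P(z,T)$ with $P(z,f)=0$ has degree at most $\deg_i(f)_\infty$ in $z_i$. So its total degree in $z$ is at most $h$. Where its highest and lowest coefficients do not vanish, both $f$ and $1/f$ are integral. Where $f$ is regular, it divides the lowest coefficient. This proves (a).

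The functions $y_j-y_j(Z)$ are regular parameters at the generic point of $Z$. Taking the terms of lowest degree in these parameters, we obtain from $P$ a nonzero relation between $x$ and $f|_Z$, of degree at most $h$ in $x$. After division by a power of $T$ it gives (b). Taking the lowest terms of a linear relation with coefficients in $\OO(Y)$ gives (c).
\end{proof}

Call a point $\xi\in U(\F)$ \emph{general for $V$} if $V\subset\OO_\xi$ and all the matrices $J_l(V)$, $J^x_l(V)$ have the same ranks at $\xi$ as over $K$.

\begin{lemma}\label{gen}
Let $E\ge0$, $h=\|E\|$ and $V\subseteq\Gamma(E)$. For $l\ge h$ the rank of $J_l^x(V)$ is $\dim_kkV$. The points that are not general for $V$ lie among the zeros of a nonzero polynomial in $z$ of degree at most $(h+2)^c$, where $c$ does not depend on $E$ or $V$.
\end{lemma}

\begin{proof}
By lemma \ref{height}(a), $J_h(V)$ has rank $\dim V$. In particular $\dim V\le(h+1)^N$. The ring $K\otimes_kK$ is a domain, so it embeds in its completion along the diagonal. Hence for large $l$ the matrix $J_l^x(V)$ has the largest possible rank $\dim_kkV$, and this rank is attained at some closed point. By lemma \ref{height}(b), it is attained there already for $l=h$.

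It therefore suffices to choose a basis of $V$ and, for each $l\le h$, a nonzero minor of maximal size in each of the two matrices, and to require that all these functions be units at $\xi$. Let $q$ be the least power of $p$ greater than $h$. By lemma \ref{frob}(a), the functions lie in $\Gamma((h+1)^NqE^+)$, and $E^+\ge0$. Now apply lemma \ref{height}(a).
\end{proof}

\section{Groups of automorphisms of fields}

We keep the notation of section \ref{secLS}. The induction step for theorem \ref{T2} is the following.

\begin{proposition}\label{main}
Let $G\le\Aut_k(K)$ be an infinite finitely generated torsion group. Then $K$ has a $G$-invariant subfield $K_1\supseteq\F$ with $N-n<\td_\F K_1<N$.
\end{proposition}

In the proof, the constants $c$ depend only on $G$, $S$ and the choices made at the beginning of section \ref{secLS}. We fix an integer $\Lambda$, which will be chosen at the end in terms of these constants.

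For $g\in G$ let $\ell(g)$ be the least $m$ such that, for each $u\in\UU$, the monomials of degree at most $m$ in $x_1,\ldots,x_n,gu$ are linearly dependent over $k$. The proof of lemma \ref{height} shows that $\ell(g)\le\|gH\|+c$. The function $\ell$ is unbounded. Otherwise the poles of all the functions $gu$ would have bounded degree on the normalization of $\mathbb P^n_{\bar k}$ in $K\otimes_k\bar k$. Then $G$ would have bounded degree over $\bar k$, and it would be finite by \textbf{\ref{weil}}.

Hence there are arbitrarily large $r_0$ and elements $g_0\in S^{r_0}$ with
$$\ell(g_0)>m_0=\max\{\ell(g)\mid g\in S^{r_0-1}\}.$$
We take $r_0$ sufficiently large in terms of $\Lambda$. By theorem \ref{T4}, the function $\delta$ of lemma \ref{poly} is polynomially bounded. So there is an $r$ such that
$$r_0\le r\le r_0^2,\qquad\delta(3r)\le c\,\delta(r).$$
Also $m_0\le r^c$, and $\|gH\|\le r^c$ for $g\in S^r$.

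\begin{lemma}\label{D}
There are an integer $1\le t\le r^c$ and a divisor $D=L+t\omega$ such that
\begin{gather*}
t<\sigma(D)<ct,\qquad t\omega\preceq D,\qquad 3H\preceq D,\qquad D^+\preceq3D,\qquad rtH_0\preceq2D,\\
gD\preceq c_0D\quad\text{for all } g\in S^{2r}.
\end{gather*}
Here $c_0$ is an integer constant, $L$ is a positive combination of at most $c$ polar divisors, and $\|L\|\le r^c$.
\end{lemma}

\begin{proof}
Fix an integer $\kappa>\max(\deg_1\omega,\,2N+2)$. Put
$$L'=L_r+(\kappa+2)H,\qquad L=L'+r\|L'\|H_0.$$
For $g\in S^{2r}$ we have $gL'\cdot L'^{N-1}\le c\delta(3r)\le cL'^N$. Siu's inequality gives $gL'\preceq cL'$. Since $gH_0=H_0$, also $gL\preceq cL$.

The inequality $\sigma(L+t\omega)\ge\kappa t$ holds for $t=1$, because $L+\omega\ge\kappa H$. By (\ref{sigma}) it implies $t\le\|L'\|$. Let $t$ be the largest integer for which it holds, and let $D=L+t\omega$.

Some space $\Gamma(mD)$ separates jets of order $2(N+1)mt$. So $0\preceq D+2t\omega$ by lemma \ref{wr}. By superadditivity and the maximality of $t$,
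$$\sigma(D)\le2\sigma(D+t\omega)=2\sigma(L+2t\omega)<4\kappa t.$$
In particular $0\preceq D+t\omega=2D-L$. The remaining assertions follow from $L\preceq2D$, $L\ge6H$, $L\ge rtH_0$ and $D-t\omega=L\ge0$.
\end{proof}

Put
$$c_1=9(1+c_0),\qquad V_1=\Gamma(D^+),\qquad V_2=\Gamma((c_1D)^+),\qquad i=(N+1)(\Lambda+2N).$$
By lemma \ref{frob}(c), the space $V_1$ separates $t$-jets.

\begin{lemma}\label{contact}
There are a point $\xi\in U(\F)$, lying on a fiber $Z$, and an element $g\in S^{2r}$ such that
\begin{enumerate}
\item[(a)] $\xi$ is general for $V_1$ and $V_2$, and $L$ vanishes on the prime divisors of $U$ through $\xi$;
\item[(b)] $g$ preserves $\OO_\xi$, acts trivially on $\OO_\xi/\mm_\xi^i$, and acts nontrivially on $\F(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonzero $\Delta\in\OO(U)$ such that each $s\in S$ induces an open immersion of $\{\Delta\ne0\}$ into $U$. Choose $u\in\UU$ such that the monomials of degree at most $m_0$ in $x,g_0u$ are independent over $k$. Let $V_3$ be their $\F$-span. Each $V_j$ lies in some $\Gamma(E)$ with $E\ge0$ and $\|E\|\le r^c$. By lemmas \ref{height} and \ref{gen}, there is a nonzero polynomial $\Psi(z)$ of degree at most $r^c$ with the following property. The set $\{\Psi\ne0\}$ lies in $z(U)$, and every point above it satisfies (a), is general for $V_3$, and is not a zero of $\Delta$.

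Let $\F_Q$ be a finite field over which $U$, $\UU$ and $S$ are defined. We can take $Q\le r^c$ to be at least eight times the degree of $\Psi$ and of the polynomials $\Psi_h$ below. Choose $y_0\in\F_Q^{N-n}$ with $\Psi(x,y_0)\not\equiv0$, and a fiber $Z$ on which $y=y_0$. It is a component of $\{y=y_0\}\subseteq U$, so it has a point above each $x_0$ with $\Psi(x_0,y_0)\ne0$.

Since $\Delta|_Z\ne0$, the group $G$ preserves the local ring of the generic point of $Z$ and acts on $\F(Z)$. Let $\bar G$ be its image. The monomials that span $V_3$ remain independent on $Z$, by lemma \ref{gen}. For $h\in S^{r_0-1}$, the same monomials in $x,hu$ are dependent on $Z$, by lemma \ref{height}(c). So $\bar g_0\notin\bar S^{r_0-1}$. By lemma \ref{growth}, there is a set $\mathcal G\subseteq S^r$ of more than $r^d$ elements with distinct images in $\bar G$. Here $d$ can be any prescribed number, provided that $r_0$ is large.

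An element $h=s_1\cdots s_r$ induces a local isomorphism into $U$ at a point of $Z$ if all the functions $(s_1\cdots s_j\Delta)|_Z$, $0\le j<r$, are units at this point. By lemma \ref{height}(b), this holds outside the zeros of a nonzero polynomial $\Psi_h(x)$ of degree at most $r^c$, and this bound does not depend on $Z$ or $Q$. Each of the polynomials $\Psi_h$ and $\Psi(x,y_0)$ vanishes on at most one eighth of $\F_Q^n$. By averaging, there is a point $\xi\in Z$ with $z(\xi)\in\F_Q^N$ and $\Psi(z(\xi))\neq0$ at which at least half of the elements of $\mathcal G$ are local isomorphisms.

The point $\xi$ is defined over an extension of $\F_Q$ of degree at most $[K:\F(z)]$. So the tuple $(hu\bmod\mm_\xi^i)_{u\in\UU}$ takes at most $r^{ci^N}$ values. For $d$ large in terms of $\Lambda$, two of our elements $h_1\ne h_2$ give the same tuple. They are then isomorphisms from one and the same local ring onto $\OO_\xi$, and they agree modulo $\mm_\xi^i$. Take $g=h_1h_2^{-1}$.
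\end{proof}

\begin{lemma}\label{rel}
There are elements $f_1,\ldots,f_\rho\in V_2$, linearly independent over $k$, and $e_1,\ldots,e_\rho\in K$, not all zero, such that
$$\sum_je_j\,\partial_x^\alpha f_j=0\quad\text{for all }|\alpha|<\Lambda t.$$
\end{lemma}

\begin{proof}
Let $\xi$, $Z$, $g$ be as in lemma \ref{contact}. The space $V_1$ separates $t$-jets at $\xi$. Hence it does so at a general point $\eta\in Z$ and at its image $\eta'\ne\eta$ under $g$. Apply lemma \ref{two} and put $l=mt$, $R=\binom{l+N}{N}$. We get $w_1,\ldots,w_{2R}\in\Gamma(2m(D^++H))$ for which
$$\Theta=\det\begin{pmatrix}\partial^\alpha w_j\\ g(\partial^\beta w_j)\end{pmatrix}_{|\alpha|,|\beta|\le l}$$
does not vanish at $\eta$. In particular $\Theta|_Z\ne0$. By Laplace expansion and lemma \ref{wr},
$$\Theta\in\Gamma(E+gE),\qquad E=2mR(D^++H)+\tfrac{Rl}{N+1}\,\omega\preceq9mRD.$$
Thus $E+gE\preceq c_1mRD$.

In the completion of $\OO_\xi$ we have
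$$g(\partial^\beta w)=\sum_\gamma\binom{\beta+\gamma}{\gamma}(gz-z)^\gamma\,\partial^{\beta+\gamma}w,\qquad gz_j-z_j\in\mm_\xi^i.$$
After subtracting a combination of the upper rows, the lower row with index $\beta$ has order at least $i(l+1-|\beta|)$. The average of $|\beta|$ is $Nl/(N+1)$. Therefore
$$\ord_\xi\Theta\ge iRl/(N+1)=(\Lambda+2N)mRt.$$

Order the monomials at $\xi$ first by the $y$-exponent, lexicographically, and then by the $x$-exponent, using an order that refines the total degree. Since $\Theta|_Z\ne0$, the initial exponent of $\Theta$ has $x$-degree at least $(\Lambda+2N)mRt$. Choose $j$ and a nonzero $u\in\Gamma(j(c_1mRD-E-gE))$. The divisors $D$, $E$ and $gE$ vanish on the prime divisors of $U$ through $\xi$, so $u\in\OO_\xi$. Apply lemma \ref{frob}(b) to $u\Theta^j\in\Gamma(jmR\,c_1D)$. We get an element $f\in V_2$ whose initial monomial has $x$-degree at least $\Lambda t$. Let $\beta$ be its $y$-exponent.

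It remains to show that the rank of $J^x_{\Lambda t-1}(V_2)$ is less than $\rho=\dim_kkV_2$. Suppose not. Since $\xi$ is general, there is a $k$-basis $f_1,\ldots,f_\rho\in V_2$ of $kV_2$ for which a minor of size $\rho$ is a unit at $\xi$. Write $f=\sum a_jf_j$ with $a_j\in k$. By Cramer's rule, the $a_j$ lie in the ideal of $\OO_\xi$ generated by the $\partial_x^\alpha f$, $|\alpha|<\Lambda t$. All monomials that occur in elements of this ideal are greater than $(y-y(\xi))^\beta$. But the $a_j$ are series in $y-y(\xi)$ alone, so all their $y$-exponents are greater than $\beta$. The same then holds for $f$, a contradiction.
\end{proof}

Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $\F$. A \emph{generic point} is an $\F$-embedding $a:K\to\Omega$, viewed as a point of $U(\Omega)$. All generic points are conjugate under $\Aut_\F(\Omega)$, and nonzero elements of $K$ are units at them. Let $[a]$ be the algebraic closure of $a(K)$ in $\Omega$, and let $\dim(b/a)$ be the transcendence degree of $b(K)$ over $[a]$.

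For generic points $a,b$ and an integer $\lambda\ge1$, write $a\to_\lambda b$ if for all $m\geq1$
\begin{equation}\label{arrow}
f\in\Omega\otimes\Gamma(mD),\quad\ord_af\ge\lambda mt\quad\Longrightarrow\quad f(b)=0.
\end{equation}
This implication then also holds for $f\in\Omega\otimes\Gamma(D')$ whenever $D'\preceq mD$: apply it to $uf^j$, where $0\ne u\in\Gamma(j(mD-D'))$. Let $d(\lambda)$ be the maximum of $\dim(b/a)$ over all pairs $a\to_\lambda b$. It is nondecreasing in $\lambda$.

\begin{lemma}\label{arr}
There is an integer constant $c_2$ with the following properties.
\begin{enumerate}
\item[(a)] If $a\to_\lambda b$ and $g\in S$, then $a\circ g\to_{c_2\lambda}b\circ g$.
\item[(b)] If $a\to_\lambda b\to_\mu b'$, then $a\to_{c_2\lambda\mu}b'$.
\item[(c)] If $\lambda\ge c_2$, then $d(\lambda)\ge1$.
\item[(d)] If $\lambda\le\Lambda/c_2$, then $d(\lambda)<n$.
\end{enumerate}
\end{lemma}

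\begin{proof}
Part (a) follows from $gD\preceq c_0D$.

(b) Let $f\in\Omega\otimes\Gamma(mD)$ and $f(b')\ne0$. Then $\ord_bf<\mu mt$. Put $l=2\mu mt$ and $R=\binom{l+N}{N}$. The space $V=\Omega\otimes V_1^{2\mu m}$ separates $l$-jets at $b$. So the image of $fV$ in the $l$-jets at $b$ has dimension at least $\binom{l/2+N}{N}\ge2^{-N}R$. Choose a basis of this image and complete it to a basis of all $l$-jets by elements of $f_0V$, where $0\ne f_0\in\Gamma(mD)$. The Wronskian $\Theta$ of these $R$ functions does not vanish at $b$. By lemmas \ref{wr} and \ref{D}, it lies in $\Omega\otimes\Gamma(D')$ for some $D'\preceq8\mu mRD$. Each column that comes from $fV$ has order at least $\ord_af-l$ at $a$. Since $a\to_\lambda b$, we get
$$2^{-N}R\,(\ord_af-l)\le\ord_a\Theta<8\lambda\mu mRt.$$
So $\ord_af<2^{N+4}\lambda\mu mt$, as required.

(c) Fix $a$ and consider the germ at $a$ of the common zeros of all $f$ that satisfy the hypothesis of (\ref{arrow}). Suppose that this germ is a point. Passing to powers, we find such functions $f_1,\ldots,f_s$, with a common $m$, that generate an $\mm_a$-primary ideal $I$. The quotient $\OO_a/I$ is spanned by $\Gamma(j_0H)$ for some $j_0$. Let $0\ne f_0\in\Gamma(mD)$; this is a unit at $a$. Then $\OO_a/I^j$ is spanned by the products of $\Gamma(j_0H)$ with the monomials of degree $j$ in $f_0,\ldots,f_s$. Hence $\Gamma(j_0H+jmD)$ separates $(j\lambda mt-1)$-jets for all $j$. As $H\preceq D$, we get $\sigma(D)\ge\lambda t$. For $\lambda\ge c_2$ this contradicts lemma \ref{D}.

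So the germ has a component of positive dimension, and it is defined over $[a]$. Let $b$ be a generic point of this component over $[a]$. Since $b$ specializes to $a$, it is generic over $\F$. Then $a\to_\lambda b$ and $\dim(b/a)\ge1$.

(d) Let $a\to_\lambda b$. We have $\Lambda tH_0\preceq2D$, because $\Lambda\le r$. Applying (\ref{arrow}) to $(u-a(u))^{\Lambda t}$ for $u\in\UU_0$, we see that $a$ and $b$ agree on $k$. With the notation of lemma \ref{rel}, put
$$f=\sum_j\sum_{|\beta|<\Lambda t}a(\partial_y^\beta e_j)\,(y-a(y))^\beta f_j\ \in\ \Omega\otimes\Gamma\big((c_1D)^++\Lambda tH_0\big).$$
The last divisor is $\preceq(c_1+4)D$. For $|\alpha|+|\gamma|<\Lambda t$ the Leibniz rule gives
$$(\partial_x^\alpha\partial_y^\gamma f)(a)=a\Big(\partial_y^\gamma\sum_je_j\,\partial_x^\alpha f_j\Big)=0.$$
So $\ord_af\ge\Lambda t$, and therefore $0=f(b)=\sum_ja(e_j)b(f_j)$. Thus $a(K)$ and $b(K)$ are not linearly disjoint over $a(k)$. Since $K/k$ is regular, they are not algebraically independent over $a(k)$. This means that $\dim(b/a)<n$.
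\end{proof}

\begin{proof}[Proof of proposition \ref{main}]
Put $\lambda_0=c_2$ and $\lambda_{j+1}=c_2^3\lambda_j^2$, and choose $\Lambda=c_2\lambda_N$. By lemma \ref{arr}, there is a $j<N$ with
$$d(\lambda_j)=d(\lambda_{j+1})=d,\qquad 1\le d<n.$$
Call a pair $(a,b)$ \emph{maximal} if $a\to_{c_2\lambda_j}b$ and $\dim(b/a)=d$. By conjugacy, every generic point occurs in such pairs both in the first and in the second place.

Fix a maximal pair $(a,b)$. For an arbitrary maximal pair $(b,b')$, let $E(b,b')\subseteq[b]$ be the algebraic closure of the field of definition of the locus of $b'$ over $[b]$. Equivalently, it is the smallest algebraically closed subfield of $[b]$ over which $b'(K)$ has transcendence degree $d$. Its transcendence degree over $\F$ is at least $N-d$. We claim that
\begin{equation}\label{cb}
E(b,b')=[a]\cap[b].
\end{equation}
Replacing $b'$ by a conjugate over $[b]$, we may assume that it is independent of $a$ over $[b]$. Its locus over $[a][b]$ then has dimension $d$. By lemma \ref{arr}(b), $a\to_{\lambda_{j+1}}b'$, so $\dim(b'/a)\le d$. Hence this locus is also the locus of $b'$ over $[a]$, and $E(b,b')\subseteq[a]\cap[b]$. On the other hand, $\dim(b/a)=d$ implies $\td_\F([a]\cap[b])\le N-d$. This proves (\ref{cb}).

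So $E(b)=E(b,b')$ depends only on $b$ and has transcendence degree $N-d$. It is invariant under $\Aut(\Omega/b(K))$. It therefore contains the coefficients of the minimal polynomials of its elements over $b(K)$. Consequently the field $K_1=b^{-1}(E(b))$ has transcendence degree $N-d$, and by conjugacy it does not depend on $b$.

Choose $b\to_{\lambda_j}b'$ with $\dim(b'/b)=d$, and let $g\in S$. By lemma \ref{arr}(a), the pair $(b\circ g,b'\circ g)$ is maximal. It defines the same two subfields of $\Omega$ as $(b,b')$. Hence $E(b\circ g)=E(b)$, that is, $gK_1=K_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{T2}]
Let $G$ be a finitely generated torsion group of automorphisms of $K$.

First let $\F$ be the algebraic closure of $\mathbb Z/p\mathbb Z$. We use induction on $N=\td_\F K$. The algebraic closure of $K^G$ in $K$ is finite over $K^G$. Passing to a subgroup of finite index, we may assume that $k=K^G$ is algebraically closed in $K$. A field is separable over the fixed field of any group of automorphisms, so $K/k$ is regular. If $G$ is infinite, then $K\ne k$, and proposition \ref{main} gives a subfield $K_1$. By induction $G$ acts on $K_1$ through a finite group. Then $\td K_1^G=\td K_1>\td k$, although $K_1^G\subseteq k$. So $G$ is finite.

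In general we may assume, by \textbf{\ref{red}}, that $K$ is finitely generated over its prime field. In characteristic $p$, a subgroup of finite index fixes the finite field of constants of $K$. Extending the constants, we return to the case above.

In characteristic zero, let $A$ be a finitely generated ring, smooth over $\mathbb Z$, with field of fractions $K$. Choose $0\ne\Delta\in A$ such that each $s\in S$ induces an open immersion $\Spec A[\Delta^{-1}]\to\Spec A$. For a large prime $p$, the ring $A/pA$ is nonzero and reduced, and $\Delta$ lies in no minimal prime over $pA$. The localizations at these primes are finitely many discrete valuation rings with uniformizer $p$, and $G$ permutes them. A subgroup of finite index preserves one of them, say $\OO$. By the case of characteristic $p$, a smaller subgroup $G_1$ of finite index acts trivially on $\OO/p\OO$. Suppose that $g\in G_1$ has prime order $l$. Write $g=1+p^j\varphi$, where $j\ge1$ and the additive map $\varphi:\OO\to\OO$ is nonzero modulo $p$. Since $p$ is odd, $g^l\equiv1+lp^j\varphi$ modulo $lp^{j+1}$, and so $g^l\neq1$. This contradiction shows that $G_1=1$.
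\end{proof}

\section{Groups of automorphisms of PI-algebras}\label{secPI}

\begin{proof}[Proof of theorem \ref{T1}]
By \textbf{\ref{red}}, let $A$ be a PI-ring with generators $a_1,\ldots,a_m$ and radical $J$. Let $G\le\Aut(A)$ be a finitely generated torsion group. We pass to subgroups of finite index several times.

We may assume that $G$ preserves each minimal prime ideal $P$. By \textbf{\ref{PI}} and theorem \ref{T2}, we may assume that $G$ fixes the center of the ring of central fractions of $A/P$. The action on this ring is then linear and finite-dimensional, so it has finite image. Thus we may assume that $G$ acts trivially on $\bar A=A/J$.

The rest follows the proof of \cite[Theorem 1.8]{BPZ}, with changes needed to allow additive torsion. The kernel of the action on $A/J^2$ stabilizes the finite chain of powers of $J$, so it is nilpotent. We may therefore assume that $J^2=0$. The maps $s-1$ are then derivations from $A$ to $J$. So $G$ acts trivially on $A/J'$, where $J'$ is the $\bar A$-bimodule generated by the finitely many elements $(s-1)a_j$, $s\in S$. On $J'$ the group acts by bimodule automorphisms.

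The ring $R=\bar A\otimes_{\mathbb Z}\bar A^{op}$ is PI. Indeed, $\bar A$ is a quotient of a ring of generic matrices, so $R$ is a quotient of a subring of a matrix ring over a commutative ring. The ring $\End_R(J')$ is a quotient of a subring of a matrix ring over $R^{op}$, and is PI as well. By Shirshov's theorem, the subring generated by the image of $G$ in it is a finitely generated abelian group. The image of $G$ acts faithfully on this group, and so it is finite. The kernel acts trivially on both $J'$ and $A/J'$. It is therefore abelian, and hence finite.
\end{proof}

\begin{proof}[Proof of theorem \ref{T3}]
By \textbf{\ref{red}} it suffices to prove (b). The ring $A$ embeds in $R=A\otimes\overline{\mathbb Q}$. Let $d$ bound the dimensions of the simple $R$-modules, and put $n=(2d)!$. Consider the set of all unital homomorphisms $A\to M_n(\overline{\mathbb Q})$. The matrix entries of elements of $A$ are functions on this set. They generate a finitely generated commutative ring $C$ without additive torsion, on which $\Aut(A)$ acts. By the commutative case \cite[Theorem 1.1(b)]{BPZ}, the group $\Aut(C)$ is virtually torsion free. So it is enough to show that an automorphism $g$ of finite order that acts trivially on $C$ is the identity.

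Let $I$ be the common kernel of all $n$-dimensional representations of $R$. It annihilates every module of dimension at most $2d$. In particular it lies in the radical $J$ of $R$. We have $(g-1)R\subseteq I$, and averaging gives $R=R^g+I$.

Suppose that $R^g\ne R$. Since $R$ is finitely generated, $R^g$ lies in a maximal proper subalgebra $M$, and $M+I=M+J=R$. The equality $M+J^2=R$ would imply $J^i\subseteq M+J^{i+1}$ for all $i$, and hence $M=R$. So $J^2\subseteq M$ by maximality. Then $M\cap J$ is an ideal of $R$. The quotient by this ideal is the split extension of $M/(M\cap J)\cong R/J$ by the bimodule $T=J/(M\cap J)$, which is simple by the maximality of $M$.

By Regev's theorem and \textbf{\ref{PI}}, the bimodule $T$ is finite-dimensional. So $T\cong\Hom(W_2,W_1)$ for simple $R$-modules $W_1,W_2$. This gives a block triangular representation of $R$ on $W_1\oplus W_2$ in which $M$ acts block diagonally and $R$ does not. Its dimension is at most $2d$, so $I$ acts as zero. This contradicts $M+I=R$.
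\end{proof}

We conclude with two examples. The first shows that theorem \ref{T3} fails in the presence of additive torsion. The automorphisms $x\mapsto x+1$ and $x\mapsto yx$ of the ring $(\mathbb Z/p\mathbb Z)[x,y,y^{-1}]$ generate the wreath product $(\mathbb Z/p\mathbb Z)\wr\mathbb Z$, which is not virtually torsion free.

The second concerns the conjecture of \cite[Section 3]{BPZ} that $J^2=0$ forces a finitely generated PI-algebra to be representable. Let $B$ be the quotient of $\mathbb Q\langle x,y\rangle$ by the cube of the ideal $(y)$ and by all words $yx^iy$ for which $i$ is not of the form $2\cdot3^a$. It satisfies the identity $[x_1,x_2][x_3,x_4][x_5,x_6]=0$, which generates the identities of upper triangular $3\times3$ matrices. So $B$ is a quotient of the algebra $R$ of two generic $3\times3$ matrices. The algebra $R$ is a domain and has zero radical. Hence
$$A=\begin{pmatrix}R&B\\0&\mathbb Q\end{pmatrix}$$
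is a finitely generated PI-algebra whose radical is the corner $B$, of zero square. The left annihilator of the subset $\{x^{3^b}y\mid b\ge j\}$ of this corner contains the element $yx^{3^a}\in R$ exactly when $a<j$. So $A$ has an infinite ascending chain of left annihilators. A finitely generated representable algebra lies in a Noetherian matrix ring and has no such chain. Thus $A$ is not representable.

\end{document}
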